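\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\sC}{\mathsf C}
\newcommand{\sR}{\mathsf R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\hG}{\widehat G}
\newcommand{\one}{\mathbf 1}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fs}{\mathfrak s}

\title{Ornstein--Zernike behavior and upper mass gap\\ for the Ising model up to the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
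We prove sharp Ornstein--Zernike asymptotics for the two-point function of the nearest-neighbor Ising model on $\Z^d$, $d\ge3$, uniformly as the temperature decreases to its critical value. In every direction, the relative error at $x$ is at most a constant times $\xi/\|x\|$, where $\xi$ is the correlation length.

We also prove that, below $1+\varepsilon$ times the mass, the energy spectrum consists of the vacuum and of one analytic band, with $\varepsilon>0$ depending only on $d$. In particular, every subsequential massive scaling limit of the three-dimensional two-point function has an isolated lowest mass. No hypothesis on the critical behavior is used.
\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

This paper is about the two-point function
\[
G(x)=\langle\sigma_0\sigma_x\rangle_\beta
\]
of the nearest-neighbor Ising model on $\Z^d$, in zero field and at $\beta<\beta_c$. For each fixed $\beta$, it is known to have Ornstein--Zernike (OZ) behavior: it is asymptotic to a direction-dependent multiple of $\|x\|^{-(d-1)/2}e^{-\nu(x)}$, where $\nu$ is a norm. The number $m=\nu(e_1)$ is the \emph{mass} and $\xi=1/m$ is the \emph{correlation length}.

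Ornstein and Zernike devised their theory to explain critical opalescence, so it is meant for the regime in which $\xi$ is large. For $d\ge3$, the known proofs lose control in this regime. They create renewal points by modifying a path at the lattice scale, at a cost that degenerates as $\beta\uparrow\beta_c$. They therefore do not show that the OZ formula becomes accurate at distances of order $\xi$. In spectral terms, they show that $m$ is isolated, but not that the gap above it is of order $m$. Only the latter statement survives a scaling limit. We prove both uniform statements in every dimension $d\ge3$.

\subsection*{A brief history}

The formula goes back to \cite{OZ}. It was proved at very high temperature in \cite{PL,BF}, among other works. The nonperturbative theory started with the self-avoiding walk \cite{CC} and reached finite-range Ising models at all $\beta<\beta_c$ in \cite{CIV}. Our starting point is the work of Aoun, Ott and Velenik \cite{AOV} on interactions of infinite range. In all these papers $\beta$ is fixed.

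Results uniform near the critical point have relied on planarity or on high dimension. The planar Ising model is exactly solvable \cite{WMTB}. D'Alimonte and Manolescu \cite{DM} obtained uniform OZ estimates, up to constants, for planar random-cluster models with $1\le q<4$. Liu and Slade \cite{LS} obtained sharp ones by lace expansion, for the self-avoiding walk with $d\ge5$ and for percolation with $d\ge15$. For the Ising model with $d\ge4$, the near-critical bounds of \cite{DP,Pa} do not reach the OZ regime; see the discussion in \cite[Section 1.1]{Pa}.

In the continuum, an upper gap is classical for weakly coupled $P(\phi)_2$ fields \cite{GJS}. It was recently obtained for two planar models: the $O(3)$ field \cite{OAI} and the critical Ising model perturbed by a magnetic field \cite{JK}.

We borrow several ideas. The path weights are those of \cite{Ai,PV}, and their monotonicity is used to control memory, as in \cite{AOV}. Exploring by slices of width $\xi$ comes from \cite{DM}. Two inequalities of Aizenman and Duminil-Copin \cite{ADC} are essential, as is the folding of currents \cite{ADTW,DP}. One-arm bounds for double currents appear in \cite{EGPS}. Finally, \cite{LMX} reports recent multiscale capacity estimates by Huang for critical three-dimensional currents. We have not seen that work, and it may overlap with the auxiliary estimates of Sections \ref{s:tools} and \ref{s:hit}.

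\subsection{Results}

We describe the results informally here and state them in Section \ref{s:main}. Let $\chi=\sum_xG(x)$. Theorem \ref{t:OZ} says that, for $\|x\|\ge\xi$,
\[
G(x)=\Psi_\beta(\hat x)\,\frac{\chi}{\xi^d}\Bigl(\frac{\xi}{\|x\|}\Bigr)^{(d-1)/2}e^{-\nu(x)}\Bigl(1+O\Bigl(\frac{\xi}{\|x\|}\Bigr)\Bigr),
\]
where the error term, and positive upper and lower bounds on $\Psi_\beta$, are uniform as $\beta\uparrow\beta_c$. Theorem \ref{t:gap} says that there is exactly one particle with energy below $(1+\varepsilon)m$, and no other excitation. Theorem \ref{t:wulff} says that the Wulff shape of $\nu$, rescaled by $\xi$, stays analytic and uniformly curved.

Our $\varepsilon$ is not optimal: the next threshold seen by the spin field is expected at $3m$. We do not address the isotropy of the limit.

\subsection{Illustration}

Take $d=3$ and let $\beta\uparrow\beta_c$, so that $\xi\to\infty$. The functions $\xi^3\chi^{-1}G(\lfloor\xi x\rfloor)$ are locally bounded off the origin and monotone in each $|x_i|$. They therefore converge almost everywhere along subsequences. By our theorems, every limit $\Gamma$ satisfies, for almost all $t\ge1$,
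\[
\int_{\R^2}\Gamma(t,y)\,dy=z\,e^{-t}+O\bigl(e^{-(1+\varepsilon)t}\bigr),\qquad z>0.
\]
Its mass spectrum thus has an atom at $1$ and does not meet $(1,1+\varepsilon)$.

\section{Definitions and conventions}

\subsection{General}

Throughout, $d\ge3$ and $\beta\in[\beta_c/2,\beta_c)$. We write $|x|$ for the supremum norm, $\|x\|$ for the Euclidean norm, $\hat x=x/\|x\|$ and $x=(x_1,x_\perp)$. The \emph{level} of $x$ is $x_1$. Let
\[
B_r(w)=\{x\in\Z^d:|x-w|\le r\},\quad B_r=B_r(0),\quad \chi_r=\sum_{x\in B_r}G(x),\quad \ell=\lceil\xi\rceil .
\]
Constants $c,C>0$ may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$. \emph{Constants do not depend on $\beta$} unless we say so. Since $G(e_1)\ge\tanh\beta$, we have $\ell\asymp\xi$.

\subsection{Ising model}

We use the Griffiths inequalities and the following known facts.
\begin{itemize}
\item[\textbf{F1}] $\nu(x)=-\lim\frac1n\log G(nx)$ extends to a norm, and $G(x)\le e^{-\nu(x)}$ \cite{ABF}.
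\item[\textbf{F2}] $G$ is nonincreasing in each $|x_i|$, and $G(x+e_i-e_j)\le G(x)$ if $x_i\ge x_j$. Hence $G(x)\le G(y)$ if $|x|\ge\|y\|_1$ \cite{MMS}.
\item[\textbf{F3}] By reflection positivity, $N\mapsto\sum_yG(N,y)$ is log-convex on $\{0,1,2,\dots\}$.
\item[\textbf{F4}] $\chi_R\le C(R/r)^2\chi_r$ for $1\le r\le R$ \cite[Theorem 5.6]{ADC}.
\end{itemize}
By F2, $G(x)\le C\chi_{|x|}|x|^{-d}$. With F4, this gives
\begin{equation}\label{e:ir}
G(x)\le C\chi_r\,r^{-d}\,(r/|x|)^{d-2}\qquad(|x|\ge r\ge1).
\end{equation}

The \emph{Wulff shape} is $\cW=\{k:k\cdot x\le\nu(x)\text{ for all }x\}$. It is convex, has the lattice symmetries, contains the $\ell^1$-ball of radius $m$ and is contained in $[-m,m]^d$. For $(0,\kappa)$ in its interior, let
\[
m(\kappa)=\max\{k_1:(k_1,\kappa)\in\cW\},
\]
so that $m(0)=m$. For finite sets $I,J$ of sites at level $0$, with $\sigma_I=\prod_{x\in I}\sigma_x$, let
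\[
\hG_N(\zeta)=\sum_{y\in\Z^{d-1}}G(N,y)e^{\zeta\cdot y},\qquad
\hG^{IJ}_N(\zeta)=\sum_{y\in\Z^{d-1}}\langle\sigma_I\sigma_{J+(N,y)}\rangle e^{\zeta\cdot y}.
\]
Then
\begin{equation}\label{e:rate}
\limsup_{N\to\infty}\tfrac1N\log\hG_N(\kappa)=-m(\kappa).
\end{equation}
Indeed, if $0\le k_1<m(\kappa)$, then $k=(k_1,\kappa)$ is interior to $\cW$ and $\sum_xG(x)e^{k\cdot x}<\infty$. If $k_1>m(\kappa)$, some $x\in\Z^d$ has $k\cdot x>\nu(x)$. Necessarily $x_1>0$, and $G(nx)e^{nk\cdot x}$ grows exponentially.

\subsection{Path representation of correlations}

Replace each site $x$ by a chain of $2d+1$ vertices, joined by edges of weight $1$. Identify $x$ with the first vertex of its chain. Attach one lattice edge to each of the other $2d$ vertices, in a translation-invariant way, and give lattice edges the weight $\tanh\beta$. In the new graph all degrees are at most $3$, and sites have degree $1$. An edge of weight $1$ is an infinite coupling, so the Ising model is unchanged, and correlation inequalities extend by continuity.

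A \emph{domain} $s$ is a set of vertices of this graph, with the induced edges. A subset of $\Z^d$ also stands for the union of its chains, and a vertex has the coordinates of its site. A \emph{tip} of $s$ is a vertex of $s$ with degree at most $2$ in $s$. Let $G_s$ be the two-point function on $s$, set to $0$ if an argument is not in $s$.

For finite $s$, let $\cZ(s)$ be the sum, over even subgraphs of $s$, of the product of the edge weights. The ratio $\cZ(s)/\cZ(s\setminus D)$ is a positive combination of correlations in $s\setminus D$. By the Griffiths inequalities, for $D\subset s\subset s'$,
\begin{equation}\label{e:gks}
G_s\le G_{s'},\qquad \cZ(s\setminus D)/\cZ(s)\ge\cZ(s'\setminus D)/\cZ(s').
\end{equation}
Paths are self-avoiding. Let $s_\gamma$ be $s$ with all vertices of $\gamma$ removed except the last one, and let
\[
q_s(\gamma)=\Bigl(\prod_{e\in\gamma}\operatorname{weight}(e)\Bigr)\frac{\cZ(s_\gamma)}{\cZ(s)}\,\one_{\{\gamma\subset s\}}.
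\]
Let $a$ be a tip and $z$ a site. A subgraph whose odd vertices are $a$ and $z$ is the disjoint union of a path and of cycles. The high-temperature expansion and \eqref{e:gks} thus give:
\begin{itemize}
\item[\textbf{P1}] $G_s(a,z)=\sum_{\gamma:a\to z}q_s(\gamma)$.
\item[\textbf{P2}] $q_s(\gamma\circ\gamma')=q_s(\gamma)q_{s_\gamma}(\gamma')$.
\item[\textbf{P3}] $q_s(\gamma)\ge q_{s'}(\gamma)$ if $\gamma\subset s\subset s'$.
\item[\textbf{P4}] Among paths from $a$ stopped on first meeting a set, those ending at a vertex $b$ have total weight at most $G_s(a,b)$.
\end{itemize}
These properties extend to infinite domains by monotone limits, since P4 and F1 show that paths going far away have uniformly small weight. We drop the subscript for $s=\Z^d$. For a nonnegative measure $\lambda$ on sites, set
\[
G_s\lambda(a)=\sum_zG_s(a,z)\lambda(z),\qquad
W^{a\lambda}_s[\mathcal E]=\sum_z\lambda(z)\sum_{\gamma:a\to z}q_s(\gamma)\one_{\{\gamma\in\mathcal E\}},
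\]
and write $W_s^{az}$ when $\lambda=\delta_z$.

\subsection{Double currents}

Let $s$ be finite. Contracting the edges of weight $1$ gives an ordinary Ising graph, whose vertices we call \emph{blocks}. Let $\bP_s$ be the law of the sum of two independent sourceless random currents on it. Let $\bP^{az}_s$ be the same law when the first current has sources $a,z$. Write $\sC(S)\subset s$ for the union of the clusters meeting $S$. Conditioning on $\sC(S)$ and using the switching lemma \cite{Ai} give the following standard facts.
\begin{itemize}
\item[\textbf{C1}] If $D\supset S\cap s$ is a union of blocks, then
\[
\bP_s(\sC(S)=D)=\mathsf w_S(D)\,\psi_s(D)^2,\qquad
\psi_s(D)=\frac{\cZ(s\setminus D)}{\cZ(s)}(\cosh\beta)^{-n_s(D)}.
\]
Here $n_s(D)$ counts the lattice edges of $s$ touching $D$, and $\mathsf w_S(D)$ is the weight of the pairs of sourceless currents on $D$ that connect all of $D$ to $S$. By \eqref{e:gks}, $\psi_s(D)$ is nonincreasing in $s$. Given $\sC(S)=D$, the rest has law $\bP_{s\setminus D}$.
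\item[\textbf{C2}] $G_s(a,z)\,\bP_s^{az}(\sC(a)\cap S=\varnothing)=\bE_s[G_{s\setminus\sC(S)}(a,z)]$.
\item[\textbf{C3}] $G_s(a,z)\,\bP_s^{az}(u\in\sC(a))=G_s(a,u)G_s(u,z)$.
\item[\textbf{C4}] $G_s(a,z)\,\bP_s^{az}(u,v\in\sC(a))\le G_s(a,u)G_s(u,v)G_s(v,z)+G_s(a,v)G_s(v,u)G_s(u,z)$.
\item[\textbf{C5}] $\sum_{\gamma:a\to z}\sum_{\eta:u\to y}q_s(\gamma)q_s(\eta)\one_{\{\gamma\cap\eta\ne\varnothing\}}\le G_s(a,y)G_s(u,z)$.
\end{itemize}
C4 is \cite[Proposition A.3]{ADC}, whose proof works on any graph. Namely, with $G'=G_{s\setminus\sC(v)}$, the event $\{u\in\sC(a),v\notin\sC(a)\}$ has weight $\bE_s[G'(a,u)G'(u,z)]$. One then expands the nonnegative product $(G_s-G')(a,u)\,(G_s-G')(u,z)$ and uses C2 and C3. For C5, read $\gamma$ and $\eta$ from the odd parts of two independent currents. If they meet, the four sources are connected, and $y,z$ can be switched.

\section{Main theorems}\label{s:main}

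\subsection{Precise statements of the results}

In these statements, $c,C,\varepsilon,\delta_0$ depend only on $d\ge3$, and $\beta\in[\beta_c/2,\beta_c)$ is arbitrary.

\begin{theorem}[Uniform OZ asymptotics]\label{t:OZ}
There is $\Psi_\beta:\mathbb S^{d-1}\to[c,C]$ such that, for all $x\in\Z^d$ with $\|x\|\ge\xi$,
\[
\left|\frac{G(x)}{\Psi_\beta(\hat x)\,\chi\,\xi^{-d}\,(\xi/\|x\|)^{(d-1)/2}\,e^{-\nu(x)}}-1\right|\le C\,\frac{\xi}{\|x\|}.
\]
\end{theorem}

\begin{theorem}[Uniform upper gap]\label{t:gap}
There are $\varepsilon,\delta_0>0$ and real analytic functions $\omega,z$ on $\{|p|<2\delta_0m\}$, with $\omega(p)-m\asymp\xi\|p\|^2$ and $z(p)\asymp\chi/\xi$, such that, for $N\ge\xi$ and $p\in[-\pi,\pi]^{d-1}$,
\[
\Bigl|\hG_N(ip)-\one_{\{|p|\le\delta_0m\}}\,z(p)\,e^{-\omega(p)N}\Bigr|\le C\,\frac\chi\xi\,e^{-(1+\varepsilon)mN}.
\]
Moreover, there are analytic functions $f_I$ such that, for all $I,J$ of odd cardinality,
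\[
\hG_N^{IJ}(ip)=\one_{\{|p|\le\delta_0m\}}\,\overline{f_I(p)}f_J(p)\,z(p)\,e^{-\omega(p)N}+O_{I,J,\beta}\bigl(e^{-(1+\varepsilon)mN}\bigr).
\]
For $I,J$ of even cardinality, $\sum_y\langle\sigma_I;\sigma_{J+(N,y)}\rangle=O_{I,J,\beta}(e^{-2mN})$.
\end{theorem}

The $\sigma_I$ span the Hilbert space of the transfer operator. Hence the energy-momentum spectrum below the energy $(1+\varepsilon)m$ consists of the vacuum and of the band $\omega$, which has multiplicity one.

\begin{theorem}[Uniform regularity of the Wulff shape]\label{t:wulff}
The hypersurface $\xi\,\partial\cW$ is analytic, and its principal curvatures lie in $[c,C]$.
\end{theorem}

The three theorems are proved in Section \ref{s:proofs}.

\subsection{Sketch of the proof and organization of the paper}

\paragraph{Step 1: Reflections and clusters.} Section \ref{s:tools} collects four inequalities valid at every scale. One of them glues two paths at a bounded cost, provided that the paths are measured by two-point functions summed over a cube.

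\paragraph{Step 2: A hitting estimate.} The main difficulty is that a path might cross a cube while contributing very little to these sums. The Simon--Lieb inequality does not rule this out, since it may lose a power of the scale. Section \ref{s:hit} rules it out, with a constant independent of the scale.

\paragraph{Step 3: Loss of memory.} In Section \ref{s:mem} we explore the path level by level. The first two steps show that, whatever its past, it forgets this past within a distance of order $\xi$ with probability bounded below.

\paragraph{Step 4: Proof of the main results.} Section \ref{s:proofs} passes to complex momenta, excludes corners of $\cW$ and inverts the Fourier transform.

\section{Reflections and clusters}\label{s:tools}

\subsection{Reflection of paths}

\begin{lemma}\label{l:refl}
Let $\sR$ be the reflection in $\HH=\{x_i=n\}$, $n\in\Z$. Suppose that $s$ contains one of the closed half-spaces bounded by $\HH$, and that the tip $a$ and the site $z$ lie in the other. Then
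\[
W_s^{az}[\gamma\text{ meets }\HH]\le G_s(a,\sR z).
\]
\end{lemma}

\begin{proof}
Suppose first that $a\in\HH$. The chains in the intact open half-space may be taken to be mirror images of the opposite ones, since this does not change the model. Treat missing vertices as isolated spins. Each coupling on the side of $z$ is then at most its mirror image. In the variables $\sigma_{\sR x}\pm\sigma_x$ and $(\sigma_u)_{u\in\HH}$, minus the Hamiltonian has nonnegative coefficients, and all a priori moments are nonnegative. Expanding the Boltzmann factor gives $G_s(a,z)\le G_s(a,\sR z)$.

In general, stop $\gamma$ when it first meets $\HH$ and apply this to the remaining domain. Every path to $\sR z$ meets $\HH$, so P1 and P2 conclude.
\end{proof}

Apply the lemma in $\Z^d$ to the $2d$ faces of a cube, and use P3 and \eqref{e:ir}. If $K\ge8$ and $s\supset B_{Kr}(w)$, we get
\begin{equation}\label{e:box}
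G_s(x,y)\ge G(x-y)-CK^{2-d}\chi_r\,r^{-d}\qquad(x,y\in B_{3r}(w)).
\end{equation}

\subsection{A domination principle}

The next lemma is a weak form of a classical principle of potential theory.

\begin{lemma}\label{l:dom}
Let $\mu,\lambda$ be nonnegative measures on $s$ and $h=G_s\lambda$. If $G_s\mu\le h$ on the support of $\mu$, then $G_s\mu\le2h$ everywhere. In particular, if $U\subset s$ is a set of sites of diameter at most $r$, then
\begin{align}
h(x)&\ge\frac1{2\chi_r}\,\min_Uh\ \sum_{u\in U}G_s(x,u),\label{e:glue}\\
h(x)&\ge\frac1{2\chi_r}\,\min_{u\in U}G_s(x,u)\ \sum_{u\in U}h(u).\label{e:harn}
\end{align}
\end{lemma}

\begin{proof}
By approximation we may take $s$ finite. If $h(x)=0$, then $G_s\mu(x)=0$. Otherwise, mix the laws $\bP_s^{xz}$ with the weights $G_s(x,z)\lambda(z)/h(x)$, and let $X=\sum_{u\in\sC(x)}\mu(u)/h(u)$. By C3, $\bE X=G_s\mu(x)/h(x)$. By C4,
\[
(\bE X)^2\le\bE X^2\le\frac2{h(x)}\sum_uG_s(x,u)\mu(u)\frac{G_s\mu(u)}{h(u)}\le2\,\bE X.
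\]
This is the first assertion. Taking $\mu=\chi_r^{-1}(\min_Uh)\one_U$ gives \eqref{e:glue}. For \eqref{e:harn}, apply \eqref{e:glue} to $G_s(\cdot,x)$ at a point $z$, and sum against $\lambda(z)$.
\end{proof}

\subsection{Sourceless clusters are small}

\begin{lemma}\label{l:arm}
If $s\supset B_r(u)$ is finite, then $\bP_s(\sC(u)\not\subset B_{r-1}(u))\le4d\,G(2re_1)$.
\end{lemma}

\begin{proof}
Let $\HH$ contain a face of $B_r(u)$, and let $V\ni u$ be a box symmetric about $\HH$. Put $\tau_x=\sigma_x\sigma_{\sR x}$. For each edge $e=xy$ with an endpoint strictly on the side of $u$, write
\[
e^{\beta(\sigma_x\sigma_y+\sigma_{\sR x}\sigma_{\sR y})}=1+f_e .
\]
Expand $\langle1-\tau_u\rangle_V$ in the $f_e$, and let $D$ be the component of $u$ in the chosen edges. We have $f_e=0$ unless $\tau_x=\tau_y$, and $\tau=1$ on $\HH$. So the terms in which $D$ meets $\HH$ vanish. In the others, the spins of $D\cup\sR D$ decouple from the rest. Averaging over them gives $\mathsf w_u(D)$, since flipping the spins of $D$ kills the term $\tau_u$. Thus
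\[
1-G_V(u,\sR u)=\sum_{D\cap\HH=\varnothing}\mathsf w_u(D)\,\psi_V(D)\,\psi_{V\setminus D}(\sR D).
\]
Let $V^+\subset V\setminus D$ be the closed half of $V$ containing $\sR u$. By C1, each term is at most $\bP_V(\sC(u)=D)^{1/2}\,\bP_{V^+}(\sC(\sR u)=\sR D)^{1/2}$. By Cauchy--Schwarz, the sum is at most $\bP_V(\sC(u)\cap\HH=\varnothing)^{1/2}$. Hence $\bP_V(\sC(u)\text{ meets }\HH)\le2G(2re_1)$.

As $V\uparrow\Z^d$, the numbers $\bP_V(\sC(u)=D)$ decrease to limits $p(D)$. These sum to $1$, because $\bP_V(v\in\sC(u))\le G(v-u)^2$ is summable in $v$. A union bound over the faces gives $\sum_{D\subset B_{r-1}(u)}p(D)\ge1-4dG(2re_1)$. For such $D$, C1 gives $\bP_s(\sC(u)=D)\ge p(D)$.
\end{proof}

\subsection{Clusters in the presence of a path}

We will remove clusters at places that depend on the path. The next lemma controls the resulting bias, without any stochastic monotonicity of currents. For $\gamma\subset s$, let
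\[
\pi(\gamma,S)=\bE_s[q_{s\setminus\sC(S)}(\gamma)]\,/\,q_s(\gamma).
\]

\begin{lemma}\label{l:hell}
If $D\cap\gamma=\varnothing$, then
\begin{equation}\label{e:hell}
\bP_s(\sC(S)=D)\,\frac{q_{s\setminus D}(\gamma)}{q_s(\gamma)}\le\sqrt{\bP_s(\sC(S)=D)\,\bP_{s_\gamma}(\sC(S)=D)}\le\bP_{s_\gamma}(\sC(S)=D).
\end{equation}
Consequently, for every event $\mathcal E$ determined by $\sC(S)$,
\begin{equation}\label{e:hell2}
\bE_s[q_{s\setminus\sC(S)}(\gamma);\mathcal E]\le q_s(\gamma)\,\bP_s(\mathcal E,\ \sC(S)\cap\gamma=\varnothing)^{1/2}.
\end{equation}
Moreover, $\pi(\gamma,S)$ is at most $1$ and nonincreasing in $S$, and
\begin{equation}\label{e:hell3}
\frac12\sum_{\gamma:a\to z}q_s(\gamma)\bP_s(\sC(S)\text{ meets }\gamma)\le\sum_{\gamma:a\to z}q_s(\gamma)(1-\pi(\gamma,S))\le\sum_{v\in S}G_s(a,v)G_s(v,z).
\end{equation}
\end{lemma}

\begin{proof}
A union of blocks of $s$ disjoint from $\gamma$ is a union of blocks of $s_\gamma$, with the same $\mathsf w_S(D)$. Since $n_{s_\gamma}(D)\le n_s(D)$,
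\[
\frac{q_{s\setminus D}(\gamma)}{q_s(\gamma)}=\frac{\cZ(s_\gamma\setminus D)/\cZ(s_\gamma)}{\cZ(s\setminus D)/\cZ(s)}\le\frac{\psi_{s_\gamma}(D)}{\psi_s(D)}.
\]
Now C1 gives \eqref{e:hell}, and Cauchy--Schwarz gives \eqref{e:hell2} and $\pi\le1$. Monotonicity follows by conditioning on the cluster $D$ of the smaller set and using $\pi\le1$ in $s\setminus D$. The first inequality of \eqref{e:hell3} follows from \eqref{e:hell2} and $1-\sqrt{1-x}\ge x/2$. The second follows from C2 and C3.
\end{proof}

\section{A hitting estimate}\label{s:hit}

This section is devoted to the following bound, which holds at all scales.

\begin{theorem}[Hitting a cube]\label{t:hit}
There are $C_0,\Lambda<\infty$ such that, for every integer $\rho\ge1$, every domain $s\supset B_{C_0\rho}(w)$, every tip $a$ and every $\lambda$,
\[
W_s^{a\lambda}[\gamma\text{ meets }B_\rho(w)]\le\Lambda\Bigl(\frac1{\chi_\rho}\sum_{u\in B_{3\rho}(w)}G_s(a,u)\Bigr)\max_{B_{3\rho}(w)}G_s\lambda .
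\]
\end{theorem}

The proof is by induction on $\rho$. A path meeting $B_\rho$ meets many cubes of a smaller scale $L$, and the induction hypothesis applies to each. We will show that many of these contributions can be made disjoint, so that they add up.

\subsection{Setting of the induction}

Call an integer $L\ge1$ \emph{regular} if $G(6dLe_1)\ge a_0\chi_LL^{-d}$, where $a_0=\frac13(25d)^{-d}$. By F2,
\begin{equation}\label{e:irreg}
L\text{ not regular}\ \Longrightarrow\ \chi_{12dL}\le\sqrt2\,\chi_{6dL}.
\end{equation}
We may take $w=0$ and, by monotone limits, $s$ finite. For $s'\subset s$, let
\[
g_{s'}(x)=\frac1{\chi_\rho}\sum_{y\in B_{3\rho}}G_{s'}(x,y),\qquad h^*=\max_{B_{3\rho}}G_s\lambda,\qquad\cV=g_s(a)h^*.
\]
By F4, $g_s\le C$ on $B_{3\rho}$. Using \eqref{e:box} and \eqref{e:harn}, fix $C_0\ge8$ so large that $g_s\ge\frac12$ on $B_{2\rho}$ and that, for regular $L$,
\begin{equation}\label{e:harnL}
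s'\supset B_{C_0L}(w)\ \Longrightarrow\ \min_{B_{3L}(w)}g_{s'}\ge\frac c{|B_{3L}|}\sum_{B_{3L}(w)}g_{s'}.
\end{equation}

Write $W=W_s^{a\lambda}[\gamma\text{ meets }B_\rho]$. We must show that $W\le\Lambda\cV$. If $a\in B_{2\rho}$, then $W\le h^*\le2\cV$. So assume that $a\notin B_{2\rho}$, and that the theorem holds with constant $\Lambda$ at all scales smaller than $\rho$.

Let $L$ be an integer with $K:=\rho/L\ge2C_0$. A \emph{cell} is a point $w\in L\Z^d\cap B_{3\rho/2}$. A path \emph{visits} $w$ if it meets $B_L(w)$. A path from $a$ that meets $B_\rho$ visits at least $K/8$ cells of $B_{5\rho/4}$. Summing the induction hypothesis over the cells gives
\begin{equation}\label{e:easy}
W\le C\Lambda\,\frac{\chi_\rho}{K\chi_L}\,\cV .
\end{equation}
This suffices when $\chi_r$ grows slowly. Otherwise there is a regular scale, and we use the next lemma.

\begin{lemma}\label{l:step}
There is $K_1$ such that, if $L$ is regular and $K\ge K_1$, then $W\le(CK^d+\Lambda/2)\cV$. Neither $K_1$ nor $C$ depends on $\Lambda$.
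\end{lemma}

\subsection{The induction step at a regular scale}

\begin{proof}[Proof of Lemma \ref{l:step}]
We use a large number $M$ and a small number $\mathsf p$, and $K_1$ is chosen last. Constants $c,C$ depend on none of $M,\mathsf p,K,\Lambda$.

\smallskip\noindent\emph{Eligible cells.} Give a cell the weight $\varphi(w)=\min\{1,2^{(5\rho/4-|w|)/L}\}$. A path \emph{approaches} $w$ when it first enters $B_{C_0L}(w)$. List the cells approached by $\gamma$ chronologically, breaking ties lexicographically. A cell in the list is \emph{eligible} if its predecessors have total weight at most $M$. The predecessors of $w$, and hence its eligibility, are determined by the path stopped when it approaches $w$.

\begin{claim}\label{c:1}
If $M$ is large, $K\ge K_1(M)$ and $\gamma$ meets $B_\rho$, then the cells that are eligible and visited have total weight at least $cM$.
\end{claim}

The visited cells weigh at least $K/8>M$, so the eligible ones weigh more than $M$. Let $\tau$ be the time at which the last eligible cell is approached. At most $C$ cells are approached at one time, so those approached strictly before $\tau$ weigh at least $M-C$. The cells with $|w|>3\rho/2-(C_0+1)L$ weigh at most $CK^d2^{-K/4}\le1$ in total. Every other cell approached before $\tau$ is within distance $(C_0+1)L$ of a cell visited before $\tau$. The latter is eligible and has comparable weight. This proves Claim \ref{c:1}.

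\smallskip\noindent\emph{Screening.} For a set $F$ of vertices, let
\[
\fs_w(F)=\frac1{|B_{3L}|\,\chi_\rho}\sum_{u\in B_{3L}(w)}\ \sum_{y\in B_{3\rho}}W_s^{uy}[\text{the path meets }F].
\]
This is increasing and subadditive in $F$. By P3, the average of $g_{s\setminus F}$ over $B_{3L}(w)$ is at least $\frac12-\fs_w(F)$. Say that $D$ is \emph{good for $w$} if $D\cap B_{C_0L}(w)=\varnothing$ and $\fs_w(D)\le\frac18$.

Let $\gamma'$ be a path stopped when it approaches $w$. If $\fs_w(\gamma')\le\frac18$ and $D$ is good for $w$, then $s'=s_{\gamma'}\setminus D$ contains $B_{C_0L}(w)$, and \eqref{e:harnL} gives
\begin{equation}\label{e:c1}
g_{s'}\ge c_1\quad\text{on }B_{3L}(w).
\end{equation}

\smallskip\noindent\emph{Marks.} Let $t=c_2/\chi_L$, with $c_2\in(0,1)$ so small that $t\chi_{6L}\max_{B_{3\rho}}g_s\le c_1/2$. Choose independent random sets $S_w$ as follows. With probability $1-\mathsf p\varphi(w)$, the set $S_w$ is empty. Otherwise it contains each site of $B_{3L}(w)$ independently with probability $t$. We write $\mathbb E$ for the expectation over these sets. Given a path that approaches $w$, let $S_{<w}$ be the union of the $S_{w'}$ over the predecessors $w'$ of $w$. Let $S_{\rm all}=\bigcup_wS_w$.

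\begin{claim}\label{c:2}
For a fixed path and an eligible cell $w$, $\ \mathbb E\,\bP_s(\sC(S_{<w})\text{ is not good for }w)\le C\mathsf pM^{2/d}$.
\end{claim}

Let $w'$ be a predecessor and $r=1+|w-w'|/L$. We assert that
\[
\mathbb E\,\bP_s\bigl(\sC(S_{w'})\text{ meets }B_{C_0L}(w)\bigr)+\mathbb E\,\bE_s\bigl[\fs_w(\sC(S_{w'}))\bigr]\le C\mathsf p\,\varphi(w')\,r^{2-d}.
\]
For the first term, this is trivial if $r\le8C_0$. Otherwise, apply Lemma \ref{l:arm} with radius $\lfloor|w-w'|/2\rfloor$ to each mark, and then \eqref{e:ir}. By \eqref{e:hell3}, the second term is at most
\[
2\mathsf p\varphi(w')\,t\max_{u\in B_{3L}(w)}\sum_{v\in B_{3L}(w')}G(u-v)g_s(v),
\]
and F4 and \eqref{e:ir} apply. Since $\varphi\le1$ and the predecessors weigh at most $M$, splitting at $r=M^{1/d}$ gives $\sum_{w'}\varphi(w')r^{2-d}\le CM^{2/d}$. Markov's inequality proves Claim \ref{c:2}.

We take $\mathsf p=cM^{-2/d}$, so that the bound in Claim \ref{c:2} is at most $\frac1{16}$.

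\smallskip\noindent\emph{A quantity bounded in two ways.} Let
\[
\Theta=\sum_w\varphi(w)\sum_{\gamma'}\mathbb E\,\bE_s\Bigl[\one_{\{D\text{ good for }w\}}\;q_{s\setminus D}(\gamma')\;\frac1{\chi_L}\sum_{u\in B_{3L}(w)}G_{s'}(b,u)\Bigr].
\]
Here $\gamma'$ ranges over the paths from $a$, stopped when they approach $w$, for which $w$ is eligible and $\fs_w(\gamma')\le\frac18$. We have written $b$ for the last vertex of $\gamma'$, $D=\sC(S_{<w})$ and $s'=s_{\gamma'}\setminus D$.

\begin{claim}\label{c:3}
$\mathsf p\,\Theta\le Cg_s(a)$.
\end{claim}

For every path $\gamma$ from $a$ to a site of $B_{3\rho}$, telescoping gives
\[
\sum_{w\text{ eligible}}\bigl[\pi(\gamma,S_{<w})-\pi(\gamma,S_{<w}\cup S_w)\bigr]\le1 .
\]
Multiply by $q_s(\gamma)/\chi_\rho$ and sum over $\gamma$. The right side becomes $g_s(a)$. On the left, fix $w$ and the stopped path $\gamma'$, and sum over its continuations. Conditioning on $D$ and writing $D'=\sC(S_w)$, we get
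\[
\bE_s\Bigl[q_{s\setminus D}(\gamma')g_{s'}(b)-\bE_{s\setminus D}\bigl[q_{s\setminus(D\cup D')}(\gamma')\,g_{s'\setminus D'}(b)\bigr]\Bigr].
\]
By \eqref{e:hell} in the domain $s\setminus D$, this is at least
\[
\bE_s\Bigl[q_{s\setminus D}(\gamma')\,\bigl\{g_{s'}(b)-\bE_{s'}[g_{s'\setminus D'}(b)]\bigr\}\Bigr].
\]
The braces are nonnegative, so we may keep only the pairs $(\gamma',D)$ occurring in $\Theta$. By C2, the braces equal the weight, under $\chi_\rho^{-1}\sum_{y\in B_{3\rho}}G_{s'}(b,y)\bP^{by}_{s'}$, of the event that $\sC(b)$ meets $S_w$. By Bonferroni's inequality, C3 and C4, their mean over $S_w$ is at least
\[
\mathsf p\varphi(w)\,t\sum_{u\in B_{3L}(w)}G_{s'}(b,u)\Bigl(g_{s'}(u)-t\sum_{v\in B_{3L}(w)}G_{s'}(u,v)g_{s'}(v)\Bigr).
\]
The last parenthesis is at least $c_1/2$, by \eqref{e:c1} and the choice of $t$. This proves Claim \ref{c:3}.

\begin{claim}\label{c:4}
$\Lambda h^*\Theta\ge cM\,(W-CK^d\cV)$.
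\end{claim}

Let $\mathcal G$ be the set of paths $\gamma$ meeting $B_\rho$ such that $\fs_w(\gamma)\le\frac18$ for all cells $w$ and $\mathbb E\,\pi(\gamma,S_{\rm all})\ge\frac34$. By C5, the integral of $\fs_w(\gamma)$ against $W_s^{a\lambda}$ is at most $\cV$. By \eqref{e:hell3} and F4, the integral of $1-\mathbb E\,\pi(\gamma,S_{\rm all})$ is at most $Ct\chi_\rho\cV\le CK^2\cV$. By Markov's inequality,
\[
W_s^{a\lambda}[\mathcal G]\ge W-CK^d\cV .
\]
In each term of $\Theta$, the domain $s'$ contains $B_{C_0L}(w)$. The induction hypothesis gives
\[
\frac{\Lambda h^*}{\chi_L}\sum_{u\in B_{3L}(w)}G_{s'}(b,u)\ge W^{b\lambda}_{s'}[\text{the path visits }w].
\]
Concatenating with $\gamma'$ by P2, we obtain
\[
\Lambda h^*\Theta\ge\sum_z\lambda(z)\sum_{\substack{\gamma:a\to z\\ \gamma\in\mathcal G}}\ \sum_{\substack{w\text{ eligible}\\ \text{and visited}}}\varphi(w)\ \mathbb E\,\bE_s\bigl[q_{s\setminus D}(\gamma);\,D\text{ good for }w\bigr].
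\]
Without the restriction on $D$, the last expectation is at least $\frac34q_s(\gamma)$, by monotonicity of $\pi$. By \eqref{e:hell2}, Jensen's inequality and Claim \ref{c:2}, the restriction costs at most $\frac14q_s(\gamma)$. Claim \ref{c:1} now yields Claim \ref{c:4}.

\smallskip
Claims \ref{c:3} and \ref{c:4} give
\[
W\le CK^d\cV+\frac{C\Lambda}{\mathsf pM}\cV .
\]
Since $d\ge3$, the product $\mathsf pM=cM^{1-2/d}$ tends to infinity with $M$. We fix $M$ large and then $K_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hit}]
Let $K_2$ be much larger than $K_1$. If $\rho\le K_2$, then P4 gives $W\le C\chi_\rho\cV\le CK_2^d\cV$.

If $\rho>K_2$, consider the powers of two in $[\rho/K_2,\rho/K_1]$. If one is regular, Lemma \ref{l:step} gives $W\le(CK_2^d+\Lambda/2)\cV$. If none is, let $L$ be the smallest. By \eqref{e:irreg} and F4, $\chi_\rho\le CK_1^2K_2^{1/2}\chi_L$. Then \eqref{e:easy} gives $W\le CK_1^2K_2^{-1/2}\Lambda\cV$. The induction closes if we fix $K_2$ large and then $\Lambda$ large.
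\end{proof}

\subsection{Consequences at the scale of the correlation length}

\begin{corollary}\label{c:xi}
\leavevmode
\begin{itemize}
\item[(i)] For each $A$, there is $c_A>0$ such that $G(x)\ge c_A\chi\xi^{-d}$ for $|x|\le A\ell$.
\item[(ii)] There is $A_0$ such that, if $s\supset B_{A_0\ell}(w)$ and $h=G_s\lambda$ with $\lambda\ge0$ on $s$, then
\[
\min_{B_{3\ell}(w)}h\ge c\,\xi^{-d}\sum_{B_{3\ell}(w)}h .
\]
\item[(iii)] $\sum_{u\in B_\ell(x)}G(u)\le C\chi e^{-\nu(x)}$ for all $x$.
\end{itemize}
\end{corollary}

\begin{proof}
By F3 and \eqref{e:rate}, $\hG_{N+1}(0)\le e^{-m}\hG_N(0)$. Hence $\chi-\chi_R\le2de^{-mR}\chi$, and F4 gives $\chi_\ell\asymp\chi$. Cover $\{|x|=7\rho\}$ by boundedly many cubes of radius $\rho$ centered on it. Theorem \ref{t:hit} and F2 give, for $N\ge10\rho$,
\[
G(Ne_1)\le C\chi_\rho^{-1}\rho^d\,G(4\rho e_1)\,G((N-10\rho)e_1).
\]
Iterating and comparing exponential rates, we get $G(4\rho e_1)\ge c\chi_\rho\rho^{-d}e^{-10m\rho}$. With F2, this proves (i). Item (ii) follows from (i), \eqref{e:box} and \eqref{e:harn}.

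Let $F(x)=\chi^{-1}\sum_{B_\ell(x)}G$. For $z\in B_\ell(x+y)$, \eqref{e:glue} and (ii) give
\[
G(z)\ge\tfrac12F(x)\min_{B_{2\ell}(y)}G\ge c\chi\xi^{-d}F(x)F(y).
\]
Thus $F(x+y)\ge cF(x)F(y)$, so $(cF(x))^n\le cF(nx)$. Letting $n\to\infty$ and using F1 proves (iii).
\end{proof}

\section{Loss of memory}\label{s:mem}

Fix $\delta\in(0,1)$. Call $\kappa$ \emph{$\delta$-admissible} if $(0,\kappa)\in(1-\delta)\cW$. In this section $\kappa$ is $\delta$-admissible, and constants may depend on $\delta$ but not on $\kappa$. For $p\in[-\pi,\pi]^{d-1}$, put $[p]=\min\{1,\xi|p|\}$. Our aim is the following result.

\begin{theorem}\label{t:mem}
There is $Z(\kappa)\asymp\chi/\xi$ such that, for $N\ge\xi$,
\begin{align}
\hG_N(\kappa)&=Z(\kappa)e^{-m(\kappa)N}\bigl(1+O(e^{-cN/\xi})\bigr),\label{e:real}\\
|\hG_N(\kappa+ip)|&\le Ce^{-c[p]^3N/\xi}\,\hG_N(\kappa).\label{e:osc}
\end{align}
For $I,J$ of odd cardinality, there are real numbers $c_I(\kappa)$, with $c_{\{0\}}=1$, such that
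\begin{equation}\label{e:IJ}
\frac{\hG^{IJ}_N(\kappa)}{\hG_N(\kappa)}=c_I(-\kappa)c_J(\kappa)+O(e^{-cN/\xi}),\qquad
\frac{\hG^{IJ}_N(\kappa+ip)}{\hG_N(\kappa)}=O(e^{-c[p]^3N/\xi}).
\end{equation}
In \eqref{e:IJ} the implicit constants, but not $c$, may depend on $I,J,\beta$.
\end{theorem}

\subsection{Estimates up to constants}

By convexity, $\delta m\le m(\kappa)\le m$. Also $|\kappa|\le m$ and $\nu(u)-\kappa\cdot u_\perp\ge\delta m|u|$. Corollary \ref{c:xi}(iii) therefore gives
\begin{equation}\label{e:tail}
\sum_{|u|\ge R}G(u)e^{\kappa\cdot u_\perp}\le C\chi e^{-cR/\xi}\qquad(R\ge0).
\end{equation}
Write $\hG_N=\hG_N(\kappa)$ and $\lambda_N(z)=e^{\kappa\cdot z_\perp}\one_{\{z_1=N\}}$. Then $G\lambda_N(u)=e^{\kappa\cdot u_\perp}\hG_{|N-u_1|}$.

\begin{lemma}\label{l:GN}
$\hG_N\asymp(\chi/\xi)e^{-m(\kappa)N}$ for $N\ge\ell$.
\end{lemma}

\begin{proof}
By F2 and Corollary \ref{c:xi}(ii), $c\,\hG_N\le\hG_{N+\ell}\le\hG_N$ for $N\ge\ell$. Let $N,N'\ge4\ell$. Cover level $N$ by the cubes $B_\ell(w)$, $w\in\{N\}\times\ell\Z^{d-1}$. Theorem \ref{t:hit} gives
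\[
\hG_{N+N'}\le C(\xi/\chi)\,\hG_N\hG_{N'}.
\]
Conversely, let $\mu(u)=c\chi^{-1}\hG_{N'}e^{\kappa\cdot u_\perp}\one_{\{|u_1-N|\le\ell\}}$. For small $c$, \eqref{e:tail} shows that $G\mu\le G\lambda_{N+N'}$ on the support of $\mu$. Lemma \ref{l:dom}, applied at $0$, gives the reverse inequality with another constant. Iterate both inequalities along the multiples of $N$ and use \eqref{e:rate}.
\end{proof}

An \emph{$n$-state} is a pair $(s,a)$, where $s\supset\{x_1\ge n\}$ is a domain and $a$ is a tip at level $n$. Let
\[
h_N(s,a)=G_s\lambda_N(a),\qquad \mathsf P_{s,a}=W_s^{a\lambda_N}/h_N(s,a).
\]
If $\gamma'$ is the path stopped on first reaching a level $n'\in[n,N]$, then $s_{\gamma'}$ and the last vertex of $\gamma'$ form an $n'$-state. By P2, these states form a Markov chain under $\mathsf P_{s,a}$. The next three lemmas concern $0$-states and apply to $n$-states by translation.

By Lemma \ref{l:GN}, we can fix an integer $A\ge C_0+A_0+6$ such that $\hG_{N+j}\le\frac12\hG_{N-j}$ whenever $(A-3)\ell\le j\le N-\ell$. Let $\Sigma=\{u\in\Z^d:|u_1-A\ell|\le3\ell\}$. By Lemma \ref{l:refl}, for $u\in\Sigma$ and $N\ge2A\ell$,
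\begin{equation}\label{e:half}
W^{u\lambda_N}[\gamma\subset\{x_1>0\}]\ge e^{\kappa\cdot u_\perp}(\hG_{N-u_1}-\hG_{N+u_1})\ge c\,e^{\kappa\cdot u_\perp}\hG_N .
\end{equation}

\begin{lemma}\label{l:alpha}
For a $0$-state, let $\alpha=\chi^{-1}\sum_{u\in\Sigma}G_s(a,u)e^{\kappa\cdot u_\perp}$. Then $h_N(s,a)\asymp\alpha\,\hG_N$ for $N\ge2A\ell$.
\end{lemma}

\begin{proof}
For the upper bound, cover level $A\ell$ by cubes as above and apply Theorem \ref{t:hit} in $s$. For the lower bound, apply Lemma \ref{l:dom} to $\mu(u)=c\chi^{-1}\hG_Ne^{\kappa\cdot u_\perp}\one_\Sigma(u)$. Its hypothesis holds by \eqref{e:tail}, \eqref{e:half} and P3.
\end{proof}

\subsection{Paths rarely backtrack}

Let $\fb_j=Ce^{-\delta j/\xi}$, with $C$ large.

\begin{lemma}\label{l:back}
Let $(s,a)$ be a $0$-state, $N\ge2A\ell$, $j\ge2$ and $s^+=s\cup\{x_1\le-j\}$. Then
\[
\mathsf P_{s,a}(\gamma\text{ reaches level }-j)\le\fb_j,\qquad1-\fb_j\le\frac{h_N(s,a)}{h_N(s^+,a)}\le1 .
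\]
If $(s',a)$ is a $0$-state that agrees with $(s,a)$ on $\{x_1>-j\}$, then $\mathsf P_{s,a}$ and $\mathsf P_{s',a}$ are within $\fb_j$ in total variation.
\end{lemma}

\begin{proof}
The pair $(s^+,a)$ is a $0$-state. Apply Lemma \ref{l:refl} in $s^+$ twice, first at level $-j$ and then at level $0$. The endpoint moves to level $-N-2j$ and then to level $N+2j$. By Lemmas \ref{l:GN} and \ref{l:alpha},
\[
W^{a\lambda_N}_{s^+}[\gamma\text{ reaches level }-j]\le h_{N+2j}(s^+,a)\le\fb_j\,h_N(s^+,a).
\]
The other paths lie in $s$, and their weight in $s$ is at least their weight in $s^+$, by P3. Also $h_N(s,a)\le h_N(s^+,a)$. So both $\mathsf P_{s,a}$ and $\mathsf P_{s',a}$ dominate the restriction of $\mathsf P_{s^+,a}$ to these paths. All the assertions follow.
\end{proof}

\subsection{A common component}

Given an integer $A_1$, the \emph{tail} of a path ending at level $N$ is its final segment, starting from its last vertex at level $A_1\ell$.

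\begin{lemma}\label{l:doeb}
There are $A_1\ge4A$ and $c_*>0$ with the following property. For $N\ge2A_1\ell$, there is a probability measure $Q$ on tails such that, for every $0$-state, the law of the tail under $\mathsf P_{s,a}$ is at least $c_*$ times the law of $\eta+(0,X+Y)$. Here $\eta,X,Y$ are independent, $\eta$ has law $Q$, and $Y$ is uniform on $\{-\ell,\dots,\ell\}^{d-1}$. Only the law of $X$ depends on the state.
\end{lemma}

\begin{proof}
For $u\in\Sigma$, let $k(u)=W_s^{au}[\gamma\subset\{x_1<A_1\ell\}]$. By Lemmas \ref{l:refl}, \ref{l:GN} and \ref{l:alpha}, we can fix $A_1$ so large that
\begin{equation}\label{e:k}
\sum_{u\in\Sigma}k(u)e^{\kappa\cdot u_\perp}\ge\chi\alpha-\sum_{|j-A\ell|\le3\ell}h_{2A_1\ell-j}(s,a)\ge\tfrac12\chi\alpha .
\end{equation}
Let $\eta$ be a possible tail, from $b$ to $z$, and let $\bar\eta$ be its reversal. The paths from $a$ with tail $\eta$ have total weight
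\[
\lambda_N(z)\,q_s(\bar\eta)\,G_{s'}(a,b),\qquad s'=s_{\bar\eta}.
\]
The domain $s'$ contains the slab $\{0\le x_1\le A_1\ell\}$. Let $U=\{u\in\Sigma:|u_\perp-b_\perp|\le(A_2+1)\ell\}$, with $A_2$ to be chosen. Apply \eqref{e:glue} to $G_{s'}(\cdot,b)$, and then Corollary \ref{c:xi}(ii) along chains of overlapping cubes covering $U$. This gives
\[
G_{s'}(a,b)\ge\frac{c(A_2)}{\chi\xi^d}\sum_{u,v\in U}G_{s'}(a,u)\,G_{s'}(v,b).
\]
By P3, $G_{s'}(a,u)\ge k(u)$ and
\[
\lambda_N(z)\,q_s(\bar\eta)\,G_{s'}(v,b)=W_s^{v\lambda_N}[\text{the tail is }\eta]\ge Q_v(\eta),
\]
where
\[
Q_v(\eta)=W^{v\lambda_N}[\gamma\subset\{x_1>0\},\text{ the tail is }\eta]\ \one_{\{|b_\perp-v_\perp|\le A_2\ell\}}
\]
does not depend on the state. By Theorem \ref{t:hit} and \eqref{e:tail}, the paths from $v$ that meet level $A_1\ell$ at transverse distance more than $A_2\ell$ from $v$ have weight at most $C(A_1)e^{-cA_2}e^{\kappa\cdot v_\perp}\hG_N$. By \eqref{e:half}, we can thus fix $A_2$ so that $Q_v$ has mass at least $c\,e^{\kappa\cdot v_\perp}\hG_N$.

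If $Q_v(\eta)>0$ and $|u_\perp-v_\perp|\le\ell$, with $u,v\in\Sigma$, then $u,v\in U$. Hence
\[
W_s^{a\lambda_N}[\text{the tail is }\eta]\ge\frac c{\chi\xi^d}\sum_{u\in\Sigma}k(u)\sum_{v\in\Sigma,\ |v_\perp-u_\perp|\le\ell}Q_v(\eta).
\]
Let $Q$ be the normalization of $\sum_{v\in\Sigma,\,v_\perp=0}Q_v$. Let $X=u_\perp$, where $u$ is chosen proportionally to $k(u)e^{\kappa\cdot u_\perp}$. Translating $v$ by $(0,y)$ translates $Q_v$ and multiplies it by $e^{\kappa\cdot y}$. By \eqref{e:k}, the right side above is therefore at least $c\alpha\hG_N$ times the announced law. Divide by $h_N(s,a)\le C\alpha\hG_N$.
\end{proof}

\subsection{Contraction}

We combine Lemmas \ref{l:back} and \ref{l:doeb} by an argument in the style of Doeblin and Fortet \cite{DF}.

\begin{lemma}\label{l:contr}
Fix $N$ and $p$. Let $f$ be a complex function on the $n$-states, $n\le N-2A_1\ell$, such that:
\begin{itemize}
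\item[(a)] $f$ is a martingale along the chain of states under each $\mathsf P_{s,a}$;
\item[(b)] translating a state by $(0,y)$ multiplies $f$ by $e^{ip\cdot y}$;
\item[(c)] $|f|\le1$, and $|f(s,a)-f(s',a)|\le\fb_j$ for $n$-states that agree on $\{x_1>n-j\}$.
\end{itemize}
Then $|f|\le Ce^{-c[p]^3(N-n)/\xi}$ on $n$-states. If $p=0$, the set of values of $f$ on $n$-states has diameter at most $Ce^{-c(N-n)/\xi}$.
\end{lemma}

\begin{proof}
Let $K\ge2A_1$ be an integer and $n_i=N-2iK\ell$. If $p\ne0$, let $x_i$ be the supremum of $|f|$ on $n_i$-states and $\theta=[p]^2$. If $p=0$, let $x_i$ be the diameter of its values and $\theta=1$. Set $x_0=1$.

Let $v_i(j)$ be the supremum of $|f(s,a)-f(s',a)|$ over $n_i$-states that agree on $\{x_1>n_i-j\}$. Couple the two paths by Lemma \ref{l:back} and stop them at level $n_{i-1}$. This gives $v_i(j)\le v_{i-1}(j+2K\ell)+2\fb_jx_{i-1}$ for $i\ge2$. With (c),
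\begin{equation}\label{e:var}
v_i(j)\le2\sum_{r=1}^i\fb_{j+2(r-1)K\ell}\;x_{i-r}.
\end{equation}

Start now from an $n_i$-state, $i\ge2$, and let $\eta$ be the tail from level $n_i+A_1\ell$. Stop $\eta$ on first reaching level $n_{i-1}$, and let $F(\eta)$ be the value of $f$ at the state that this stopped path defines in the domain $\Z^d$. By Lemma \ref{l:back}, with probability at least $1-\fb_{K\ell/2}$ the path does not return to level $n_i+A_1\ell$ after reaching level $n_i+K\ell$. In that case, the state just defined agrees with the true $n_{i-1}$-state on $\{x_1>n_{i-1}-K\ell\}$. So
\[
|f(s,a)-\mathsf E_{s,a}F(\eta)|\le v_{i-1}(K\ell)+2\fb_{K\ell/2}\,x_{i-1}.
\]
If $p=0$, then $F$ is translation invariant. By Lemma \ref{l:doeb}, the values of $\mathsf E_{s,a}F$ then have diameter at most $(1-c_*)x_{i-1}$. If $p\ne0$, the same lemma and (b) give
\[
|\mathsf E_{s,a}F|\le\bigl(1-c_*+c_*|\mathsf Ee^{ip\cdot Y}|\bigr)x_{i-1},\qquad|\mathsf Ee^{ip\cdot Y}|\le1-c[p]^2.
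\]
In both cases, inserting \eqref{e:var}, we find $c_3\in(0,1)$ such that
\[
x_i\le(1-c_3\theta)x_{i-1}+\sum_{r=1}^i\bigl(Ce^{-\delta K/2}\bigr)^rx_{i-r}\qquad(i\ge2).
\]
Choose $K\asymp\log(2/\theta)$ with $Ce^{-\delta K/2}\le c_3\theta/8$. By induction, $x_i\le4(1-c_3\theta/2)^i$. By (a), the values of $f$ at levels $n\le n_i$ are averages of its values at level $n_i$. Since $\theta/K\ge c\theta^{3/2}$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:mem}}

We may assume that $N\ge8A_1\ell$. We apply Lemma \ref{l:contr} to constant multiples of three functions.

\smallskip\noindent\emph{Proof of \eqref{e:osc}.} Take $f(s,a)=\mathsf E_{s,a}e^{ip\cdot z_\perp}$, where $z$ is the endpoint. Condition (c) holds by Lemma \ref{l:back}. Evaluate $f$ at the state $(\Z^d,0)$.

\smallskip\noindent\emph{Proof of \eqref{e:real}.} For $j\ge1$, take $f=e^{m(\kappa)j}h_{N+j}/h_N$ and $p=0$. Condition (a) follows from P2. Condition (c) holds up to a constant independent of $j$, by Lemmas \ref{l:GN}, \ref{l:alpha} and \ref{l:back}. The value of $f$ at $(\Z^d,(N-N')e_1)$ is
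\[
r_{N'}=e^{m(\kappa)j}\hG_{N'+j}/\hG_{N'} .
\]
For $N'\ge N$, it is an average of values at $0$-states. So $\{r_{N'}:N'\ge N\}$ has diameter at most $Ce^{-cN/\xi}$. By Lemma \ref{l:GN}, the products $r_Nr_{N+j}\cdots r_{N+ij}$ stay bounded away from $0$ and $\infty$. Hence $1$ lies between the infimum and the supremum of this set, and $|r_N-1|\le Ce^{-cN/\xi}$ for every $j$. Thus $e^{m(\kappa)N}\hG_N$ converges at the stated rate.

\smallskip\noindent\emph{Proof of \eqref{e:IJ}.} Implicit constants may now depend on $I,J,\beta$. Take
\begin{align*}
f(s,a)&=\frac1{h_N(s,a)}\sum_ye^{(\kappa+ip)\cdot y}\langle\sigma_a\sigma_{J+(N,y)}\rangle_s\\
&=\mathsf E_{s,a}\Bigl[e^{ip\cdot z_\perp}\sum_{v\in J}e^{-(\kappa+ip)\cdot v_\perp}\langle\sigma_{(J\setminus\{v\})+z-v}\rangle_{s\setminus\gamma}\Bigr].
\end{align*}
The second expression comes from the high-temperature expansion, in which the sources are paired by disjoint paths. It shows that $f$ is bounded and satisfies (a) and (b).

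For (c), let $\gamma$ stay above level $n-j$, and let $s^+=s\cup\{x_1\le n-j\}$. By \eqref{e:gks}, replacing $s$ by $s^+$ changes the last correlation by at most the weight of the pairings in which some path reaches level $n-j$. By P4, this weight is $O(\hG_j(0))=O(e^{-j/\xi})$. With Lemma \ref{l:back}, this gives (c).

If $p=0$, the closed convex hull of the values of $f$ on $n$-states depends only on $N-n$, and decreases with it. By Lemma \ref{l:contr}, it shrinks exponentially to a point $c_J(\kappa)$.

Now expand $\langle\sigma_I\sigma_{J+(N,y)}\rangle$. An odd number of paths joins the two sets. Summing over paths one at a time with \eqref{e:gks}, the terms with at least three such paths are bounded by products of three two-point functions. They contribute $O(e^{-2mN}\hG_N)$ to $\hG^{IJ}_N$. The terms with exactly one add up to
\[
\sum_{a\in I}\sum_\eta q(\eta)\,\langle\sigma_a\sigma_{J+(N,y)}\rangle_{\Z^d\setminus\eta}.
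\]
Here $\eta$ runs over the families of disjoint paths pairing $I\setminus\{a\}$, whose weights $q(\eta)$ sum to at most $1$. Those reaching level $n=\lfloor N/2\rfloor$ have total weight $O(e^{-mN/2})$, by P4. For any other $\eta$, stop the path from $a$ at level $n$. The weighted sum over $y$ then equals $G_{\Z^d\setminus\eta}\lambda_N(a)$, which is $O(\hG_N)$, times an average of $f$ over $n$-states.

This proves the second estimate in \eqref{e:IJ}. For $p=0$, comparison with the case $J=\{0\}$, where $f=1$, gives
\[
\hG_N^{IJ}(\kappa)=c_J(\kappa)\,\hG_N^{I\{0\}}(\kappa)+O(e^{-cN/\xi}\hG_N).
\]
By symmetry, $\hG_N^{I\{0\}}(\kappa)=\hG_N^{\{0\}I}(-\kappa)$ and $\hG_N(-\kappa)=\hG_N(\kappa)$. A second use of the last display concludes. \qed

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{Complex momenta}

We use the two-constants theorem, applied to one variable at a time, in the following form. If a holomorphic function on a polydisc centered at $0$ is bounded by $1$, and by $\epsilon$ at real points, then it is bounded by $\epsilon^\vartheta$ on the polydisc of half the radius. Here $\vartheta>0$ depends only on $d$.

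\begin{lemma}\label{l:anal}
Let $\kappa_0$ be $2\delta$-admissible. The functions $m(\cdot)$ and $Z$ extend holomorphically to $\{|\zeta-\kappa_0|<cm\}$. There, $|m(\zeta)|\le Cm$, $|Z(\zeta)|\asymp\chi/\xi$, and \eqref{e:real} holds. The eigenvalues of $-\nabla^2m(\kappa_0)$ lie in $[c\xi,C\xi]$. Constants depend only on $d$ and $\delta$.
\end{lemma}

\begin{proof}
Real points within $\delta m/d$ of $\kappa_0$ are $\delta$-admissible. The concave function $m(\cdot)$ is $C$-Lipschitz within half this distance. So, on a fixed polydisc,
\[
F_N(\zeta)=(\xi/\chi)\,e^{m(\kappa_0)N}\hG_N(\kappa_0+m\zeta)
\]
is holomorphic and bounded by $Ce^{C|\zeta|N/\xi}$. Let $\Delta_N=F_{N+\ell}^2-F_NF_{N+2\ell}$. It is bounded by $Ce^{2C|\zeta|N/\xi}$, and by \eqref{e:real} it gains a factor $e^{-cN/\xi}$ at real points. By the two-constants theorem, $|\Delta_N|\le Ce^{-c_4N/\ell}$ on a small enough fixed polydisc.

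Fix $\epsilon>0$ much smaller than $c_4$, and then a large integer $n_0$. For $n_0\ell\le N<(n_0+1)\ell$, put $r_n=F_{N+(n+1)\ell}/F_{N+n\ell}$. By \eqref{e:real} at $\kappa_0$ and Cauchy's estimates, $|F_N|\ge c$ and $|r_0-1|\le\epsilon$ on a polydisc whose radius depends on $n_0$, while $c$ does not. Now
\[
|r_{n+1}-r_n|=\frac{|\Delta_{N+n\ell}|}{|F_{N+n\ell}F_{N+(n+1)\ell}|}.
\]
By induction, $|r_n-1|\le2\epsilon$ and $|r_{n+1}-r_n|\le Ce^{-c_4(n_0+n/2)}$. Hence $r_n$ converges to a holomorphic function $r$, and
\[
F_{N+n\ell}=A_N\,r^n\bigl(1+O(e^{-c_4n/2})\bigr),
\]
with $A_N$ holomorphic and $|A_N|\asymp1$. At real points, $r=e^{-\ell(m(\kappa_0+m\zeta)-m(\kappa_0))}$. So $\log r$ extends $m(\cdot)$, and then $A_N$ extends $Z$. By the identity theorem, the extensions do not depend on $N$.

For small real $p$, comparing exponential rates in \eqref{e:osc} gives
\[
c\,\xi^2|p|^3\le\operatorname{Re}m(\kappa_0+ip)-m(\kappa_0)=-\tfrac12\,p\cdot\nabla^2m(\kappa_0)p+O(\xi^3|p|^4).
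\]
Taking $\xi|p|$ to be a small constant gives the lower bound on $-\nabla^2m(\kappa_0)$. The upper bound is Cauchy's estimate.
\end{proof}

\subsection{The upper gap}

\begin{proof}[Proof of Theorem \ref{t:gap}]
Apply Lemma \ref{l:anal} at $\kappa_0=0$, and set $\omega(p)=m(ip)$ and $z(p)=Z(ip)$. These are real, since $m(\cdot)$ and $Z$ are even and real at real points. For small $\delta_0$, we have $\omega(p)-m\asymp\xi\|p\|^2$. The first estimate follows from the lemma for $|p|\le\delta_0m$, and from \eqref{e:osc} for $|p|>\delta_0m$.

For odd $I,J$, the function $\hG^{IJ}_N(\zeta)e^{m(\zeta)N}/Z(\zeta)$ is holomorphic near $0$ and is $O(e^{C|\zeta|N})$. By \eqref{e:IJ}, its increments in $N$ are $O(e^{-cN/\xi})$ at real points. By the two-constants theorem, it converges at rate $e^{-c'N/\xi}$ for $|\zeta|<2\delta_0m$, after decreasing $\delta_0$. Neither $c'$ nor $\delta_0$ depends on $I,J,\beta$. The case $I=\{0\}$ extends $c_J$ holomorphically, and in general the limit is $c_I(-\zeta)c_J(\zeta)$. Set $f_I(p)=c_I(ip)$. For $|p|>\delta_0m$, use the second part of \eqref{e:IJ}.

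For even $I,J$, the terms with no path joining the two sets sum to at most $\langle\sigma_I\rangle\langle\sigma_J\rangle$, by \eqref{e:gks}. The others contain two such paths. After summation over $y$, they contribute $O(e^{-mN}\hG_N(0))=O(e^{-2mN})$.
\end{proof}

\subsection{Regularity of the Wulff shape}

To treat all directions, we must check that the relevant tilts are admissible. This would fail if $\xi\cW$ developed a corner like that of a cube.

\begin{lemma}\label{l:margin}
There is $\delta=\delta(d)>0$ such that $k_\perp$ is $2\delta$-admissible whenever $k\in\partial\cW$ and $k_1=|k|$.
\end{lemma}

\begin{proof}
We use induction on the number of nonzero coordinates of $k$, decreasing $\delta$ at each of the $d$ steps. If there is only one, then $k_\perp=0$.

Otherwise, let $k^*=t\,(0,k_\perp)\in\partial\cW$, with $t\ge1$. It has fewer nonzero coordinates than $k$. By symmetry, assume that $k_2^*=|k^*|$. The induction hypothesis lets us apply Lemma \ref{l:anal} at $k^*$, in the direction $e_2$. Near $k^*$, the set $\cW$ thus lies below the graph of a $C$-Lipschitz function of the other coordinates. This function is even in the first coordinate, with second derivative at most $-c\xi$ in a neighborhood of size $cm$. So there are $c_5\le1/d$ and $c_6>0$ such that $k^*+c_5me_1$ is at distance at least $c_6m$ from $\cW$.

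On the other hand, $k_1\ge m/d$, so $(c_5m,k_\perp)\in\cW$. Therefore $|k^*-(0,k_\perp)|\ge c_6m$. Since $|k^*|\le m$, we get $1/t\le1-c_6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:wulff}]
Up to a lattice symmetry, every $k\in\partial\cW$ has $k_1=|k|$. By Lemma \ref{l:margin}, $\partial\cW$ is the graph of $m(\cdot)$ near $k$, and Lemma \ref{l:anal} applies at $k_\perp$.
\end{proof}

\subsection{Local limit theorem and OZ asymptotics}

\begin{proof}[Proof of Theorem \ref{t:OZ}]
By symmetry, assume that the coordinates of $x$ are nonnegative and that $N=x_1=|x|$. Let $k\in\partial\cW$ satisfy $k\cdot x=\nu(x)$. It is unique by Theorem \ref{t:wulff}, and $k_1=|k|$ by symmetry and rearrangement. So Lemma \ref{l:anal} applies at $\kappa=k_\perp$, with constants depending only on $d$. We have $k_1=m(\kappa)$ and $x_\perp=-N\nabla m(\kappa)$. Define $\Psi_\beta(\hat x)$ by
\[
\mathcal M(x):=\frac{Z(\kappa)\,e^{-k\cdot x}}{\sqrt{\det(-2\pi N\nabla^2m(\kappa))}}=\Psi_\beta(\hat x)\,\frac\chi{\xi^d}\Bigl(\frac\xi{\|x\|}\Bigr)^{(d-1)/2}e^{-\nu(x)} .
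\]
Then $\Psi_\beta\asymp1$. For $\xi\le\|x\|\le C\xi$, the theorem follows from $G(x)\le C\chi|x|^{-d}$. Assume from now on that $N/\xi$ is large.

Since \eqref{e:osc} has no decay in $p$, we smooth before inverting. Let $r=\lfloor\xi^2/N\rfloor$, and let $\phi$ be the law of the sum of two independent uniform points of $\{0,\dots,r\}^{d-1}$. By Parseval's identity, $\int|\hat\phi|\le C(N/\xi^2)^{d-1}$. For $x'=(N',y')$ with $|x'-x|\le2dr$,
\[
\sum_w\phi(w)\,G(N',y'+w)\,e^{\kappa\cdot(y'+w)}=\int_{[-\pi,\pi]^{d-1}}\hG_{N'}(\kappa+ip)\,e^{-ip\cdot y'}\,\hat\phi(p)\,\frac{dp}{(2\pi)^{d-1}},
\]
where $\hat\phi(p)=\sum_w\phi(w)e^{-ip\cdot w}$. Fix a small $c_7>0$. By \eqref{e:osc}, the region $|p|>c_7m$ contributes at most
\[
C\,\hG_{N'}(\kappa)\,\xi^{1-d}\,(N/\xi)^{d-1}e^{-cN/\xi}.
\]
In the region $|p|\le c_7m$, use Lemma \ref{l:anal} and put $p=v/\sqrt{N\xi}$. After division by $Z(\kappa)e^{-m(\kappa)N'}$, the integrand equals
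\[
e^{\frac1{2\xi}v\cdot\nabla^2m(\kappa)v}\Bigl(1+\sqrt{\xi/N}\,P(v)\Bigr)+O\Bigl(\frac\xi N\,(1+|v|^6)\,e^{-c|v|^2}\Bigr),
\]
where $P$ is an odd polynomial. This is Taylor's formula, together with $|N'\nabla m(\kappa)+y'|\le Cr$ and $\hat\phi(p)=1+O(r|p|)$. The odd term integrates to zero. Since $mr\le\xi/N$, we conclude that
\begin{equation}\label{e:smooth}
\sum_w\phi(w)\,G(x'+(0,w))=\mathcal M(x)\bigl(1+O(\xi/N)\bigr).
\end{equation}

It remains to remove the smoothing. Let
\[
x^-=x-2dr\,e_1-2r\sum_{j\ge2:\ x_j\ge2r}e_j .
\]
For $w\in\{0,\dots,2r\}^{d-1}$, F2 gives
\[
G(x+(0,w))\le G(x)\le G(x^-+(0,w)).
\]
For the second inequality, start from $x^-+(0,w)$. For each $j\ge2$ with $x_j<2r$, move $w_j$ units from coordinate $j$ to the first coordinate, which is larger. This does not increase $G$, and leads to a point that is coordinatewise between $0$ and $x$. Applying \eqref{e:smooth} with $x'=x$ and $x'=x^-$ completes the proof.
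\end{proof}

\end{document}
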